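\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\M}{\widetilde M}

\begin{document}

\begin{center}
{\large\bf On the Moduli of Ramanujan Type Congruences for Partitions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 5mm
\noindent{\bf Abstract.} Ramanujan discovered congruences of the form $p(Mn+B)\equiv 0\pmod M$, and suggested that no prime other than $5$, $7$ and $11$ can be involved in such a modulus. Ahlgren and Boylan confirmed this for prime $M$. We show that the suggestion is true for all prime powers and false in general. For a prime $\ell\ge 13$, we prove that $p(n)$ does not vanish modulo $\ell$ on any progression whose difference is a power of $\ell$. More generally, a congruence modulo $\ell$ with difference $\ell^am$ always extends to one with difference $\ell m$. The reason is that every newform in a certain space of weight $\ell-3$ and level $6$ is ordinary at $\ell$. For partitions with designated summands, we exclude congruences modulo $\ell$ with difference $\ell^a$ for all $\ell\ge5$. In the opposite direction, we show that every integer prime to $6$ divides the modulus of some congruence $p(Mn+B)\equiv0\pmod M$. An example is $M=13\cdot5^{13}$.

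\section{Introduction}

Let $p(n)$ be the number of partitions of $n$, with $p(n)=0$ for $n<0$. A congruence on a progression $An+B$ is always meant to hold for all integers $n$. Ramanujan found that
\begin{equation}\label{ram}
\begin{split}
p(5n+4)&\equiv0\pmod5,\\
p(7n+5)&\equiv0\pmod7,\\
p(11n+6)&\equiv0\pmod{11}.
\end{split}
\end{equation}
By the work of Watson \cite{Watson} and Atkin \cite{Atkin67}, we have
\begin{equation}\label{simple}
p(Mn+B)\equiv0\pmod M
\end{equation}
whenever $M=5^a7^b11^c$ with $b\le2$ and $24B\equiv1\pmod M$. Ramanujan \cite{Ramanujan} wrote: ``It appears that there are no equally simple properties for any moduli involving primes other than these three.''

Radu \cite{Radu12} showed that $p(n)$ has no congruence modulo $2$ or $3$ on any progression. Congruences modulo other primes do exist, as shown by Atkin \cite{Atkin68}, Ono \cite{Ono} and Ahlgren \cite{Ahlgren}, but their progressions have differences much larger than the modulus. Building on work of Kiming and Olsson \cite{KO}, Ahlgren and Boylan proved Ramanujan's assertion for prime moduli.

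\begin{thm}[\cite{AB}]\label{AB}
If $\ell$ is prime and $p(\ell n+B)\equiv0\pmod\ell$, then this is one of the congruences \eqref{ram}.
\end{thm}

Analogues for prime moduli have recently been obtained for other functions, see Rolen \cite{Rolen} and Wang \cite{Wang}. Ahlgren, Beckwith and Raum \cite{ABR} showed that congruences modulo $\ell$ with difference $\ell Q$, where $Q$ is prime, are scarce.

Theorem \ref{AB} does not exclude a congruence which first appears on a progression with difference $\ell^a$ for some large $a$. Ono \cite{Ono} proved that the series
\[
F_v=\sum_{n}p\Big(\frac{\ell^vn+1}{24}\Big)q^n
\]
are eventually periodic in $v$ modulo $\ell$, where $p(x)=0$ if $x$ is not an integer. Their structure was studied further by Yang \cite{Yang11}, Folsom, Kent and Ono \cite{FKO}, and Boylan and Webb \cite{BW}. For a given $\ell$, a finite computation decides whether $F_v$ eventually vanishes modulo $\ell$. As far as we know, this has not been decided for all $\ell$.

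In this paper, we prove that higher powers of $\ell$ in the difference never produce a new congruence modulo $\ell$.

\begin{thm}\label{reduce}
Let $\ell\ge5$ be prime, let $a\ge1$, and let $m$ be a positive integer prime to $\ell$. If $p(\ell^amn+B)\equiv0\pmod\ell$, then $p(\ell mn+B)\equiv0\pmod\ell$.
\end{thm}

Taking $m=1$, and using Theorem \ref{AB} and Radu's theorem, we obtain Ramanujan's assertion for all prime powers in a strong form.

\begin{thm}\label{powers}
Let $\ell$ be prime and $a\ge1$. Then $p(\ell^an+B)\equiv0\pmod\ell$ if and only if $\ell\in\{5,7,11\}$ and $24B\equiv1\pmod\ell$. In particular, a prime power $M$ satisfying \eqref{simple} is a power of $5$, $7$ or $11$.
\end{thm}

The main step is to show that Ono's sequence is periodic from its first term.

\begin{thm}\label{period}
For every prime $\ell\ge13$ there is an even integer $T>0$ such that $F_{v+T}\equiv F_v\pmod\ell$ for all $v\ge1$.
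\end{thm}

On the progressions where Watson and Atkin found divisibility by high powers of $5$, $7$ and $11$, the larger primes behave in the opposite way. The following theorem refines Newman's conjecture for powers of $\ell$, which is known by the work of Ahlgren and Boylan.

\begin{thm}\label{newman}
Let $\ell\ge13$ be prime, let $a,e\ge1$, and let $24B\equiv1\pmod{\ell^a}$. Then $p(\ell^an+B)$ lies in each residue class modulo $\ell^e$ for infinitely many $n$.
\end{thm}

The same question arises for the number $PD(n)$ of partitions with designated summands. Andrews, Lewis and Lovejoy \cite{ALL} showed that
\begin{equation}\label{PDgen}
\sum_{n=0}^\infty PD(n)q^n=\frac{\eta(6z)}{\eta(z)\eta(2z)\eta(3z)},
\end{equation}
where $q=e^{2\pi iz}$ and $\eta(z)=q^{1/24}\prod_{n\ge1}(1-q^n)$, and that $3$ divides $PD(3n+2)$. Chen, Ji, Jin and Shen \cite{CJJS} explained this congruence by a product identity and by a rank. It has no analogue for any larger prime.

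\begin{thm}\label{PD}
There is no congruence $PD(\ell^an+B)\equiv0\pmod\ell$ with $\ell\ge5$ prime and $a\ge1$.
\end{thm}

For general moduli, however, Ramanujan's assertion fails. The modulus may involve any primes other than $2$ and $3$, and it may even exceed the difference by an arbitrarily large factor.

\begin{thm}\label{composite}
Let $m$ be a positive integer prime to $6$. There are infinitely many multiples $A$ of $m$ for which there is a congruence
\[
p(An+B)\equiv0\pmod{mA}.
\]
\end{thm}

For example, with $M=13\cdot5^{13}$ we shall see that
\begin{equation}\label{example}
p(15869140625\,n+10976155599)\equiv0\pmod{15869140625}.
\end{equation}
The moduli that we construct are all divisible by $5$. We do not know whether every $M>1$ satisfying \eqref{simple} must be divisible by $5$, $7$ or $11$.

Section 2 contains the proofs of Theorems \ref{reduce}--\ref{PD}. They use Yang's description \cite{Yang14} of the Shimura correspondence for the eta multiplier, together with filtrations of modular forms modulo $\ell$. Composite moduli are treated in Section 3.

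\section{Proofs}

Throughout this section, $\ell\ge5$ is prime. Write
\[
E=\eta(24z),\qquad F=\frac1E=\sum_NP(N)q^N,\qquad P(N)=p\Big(\frac{N+1}{24}\Big).
\]
The function $E$ is a cusp form of weight $1/2$ on $\Gamma_0(576)$ with character $\leg{12}{\cdot}$. For a Laurent series $X=\sum c(n)q^n$, put
\[
X|U=\sum c(\ell n)q^n,\qquad \theta X=\sum nc(n)q^n.
\]
Thus $F_v=F|U^v$. For series $X$ and $Y$ over $\mathbb F_\ell$ we have
\begin{equation}\label{frob}
(XY^\ell)|U=(X|U)Y,\qquad \theta(XY^\ell)=(\theta X)Y^\ell,\qquad (X|U)^\ell=X-\theta^{\ell-1}X.
\end{equation}
Moreover, if $\epsilon=\pm1$ and $c(n)=0$ for all $n$ with $\leg n\ell=\epsilon$, then Euler's criterion gives
\begin{equation}\label{half}
X+\epsilon\,\theta^{(\ell-1)/2}X=(X|U)^\ell.
\end{equation}

Let $L$ be prime to $\ell$, with $L=1$ or $L\ge5$. Let $\M_k(L)$ be the space of modular forms of integral weight $k$ on $\Gamma_1(L)$ over $\overline{\mathbb F}_\ell$, identified with their expansions at $\infty$. Multiplication by the Hasse invariant gives $\M_k(L)\subseteq\M_{k+\ell-1}(L)$. The filtration $w(H)\ge0$ of a nonzero form $H$ is the least weight in which it occurs, and $w(H)=0$ only if $H$ is constant. We put $w(0)=-\infty$. The following facts are standard, see Katz \cite{Katz} and Gross \cite[Section 4]{Gross}.

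\begin{thm}\label{filt}
Let $H\in\M_k(L)$ be nonzero.
\begin{itemize}
\item[\rm(i)] We have $w(H)\equiv k\pmod{\ell-1}$ and $w(H^i)=iw(H)$ for $i\ge1$.
\item[\rm(ii)] The series $\theta H$ lies in $\M_{k+\ell+1}(L)$ and vanishes at every cusp. We have $w(\theta H)\le w(H)+\ell+1$, with equality if and only if $\ell\nmid w(H)$.
\item[\rm(iii)] If $k\ge2$, then $H|U\in\M_k(L)$.
\end{itemize}
\end{thm}

If $H$ has coefficients in $\mathbb F_\ell$, the last identity in \eqref{frob} shows that $H|U$ vanishes at every cusp at which $H$ vanishes, and that
\begin{equation}\label{Ubound}
\ell\,w(H|U)\le w(H)+\ell^2-1.
\end{equation}

Let $g=\sum b(n)q^n$ be a cusp form of weight $\lambda+1/2$ on $\Gamma_0(L)$ with a real character $\chi$. For a prime $Q\nmid L$, the coefficient of $q^n$ in $g|T(Q^2)$ is
\begin{equation}\label{hecke}
b(Q^2n)+\chi(Q)\leg{(-1)^\lambda n}{Q}Q^{\lambda-1}b(n)+Q^{2\lambda-1}b(n/Q^2),
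\end{equation}
see Shimura \cite{Shimura}. We need the following theorem of Yang.

\begin{thm}[{\cite[Theorem 1]{Yang14}}]\label{yang}
Let $0<r<24$ be prime to $6$, let $s\ge0$ be even, and suppose that $r+2s\ge5$. The space
\[
\mathcal S_{r,s}=\{E^r\phi(24z):\phi\in M_s(\mathrm{SL}_2(\mathbb Z))\}
\]
is stable under $T(Q^2)$ for every prime $Q\ge5$. The eigenvalues of $T(Q^2)$ on it are the numbers $\leg{12}Qb(Q)$, where $\sum b(n)q^n$ runs over the normalized newforms of weight $r+2s-1$ on $\Gamma_0(6)$ with Atkin--Lehner eigenvalues $-\leg8r$ at $2$ and $-\leg{12}r$ at $3$.
\end{thm}

The next theorem is the key observation. Its proof begins with the classical theta cycle of a nonordinary form, as in Jochnowitz \cite{Jochnowitz}. For our weight the cycle passes through weight $6$, whatever $\ell$ is, and there the Atkin--Lehner signs lead to a contradiction.

\begin{thm}\label{ordinary}
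Let $\ell\ge13$. Let $g=\sum b(n)q^n$ be a normalized newform of weight $\ell-3$ on $\Gamma_0(6)$ with Atkin--Lehner eigenvalues $-\leg2\ell$ at $2$ and $-\leg3\ell$ at $3$. Then $b(\ell)$ is a unit at every prime above $\ell$.
\end{thm}

\begin{proof}
Suppose that $b(\ell)$ vanishes modulo a prime above $\ell$, and regard $g$ as an element of $\M_{\ell-3}(6)$ by reduction modulo this prime. The Hecke relation at $\ell$ gives $g|U=0$, so that
\begin{equation}\label{cycle}
\theta^{\ell-1}g=g.
\end{equation}
Since $0<\ell-3<\ell-1$, we have $w(g)=\ell-3$. By Theorem \ref{filt}, $w(\theta^3g)=4\ell$ and
\[
w(\theta^4g)=5\ell+1-j(\ell-1)
\]
for some $j\ge1$. This filtration is nonnegative, so $j\le5$. It is congruent to $j+1$ modulo $\ell$. If $j\le4$, then none of $j+1,j+2,\ldots,j+\ell-5$ is divisible by $\ell$, and hence
\[
w(\theta^{\ell-1}g)=w(\theta^4g)+(\ell-5)(\ell+1)>\ell-3,
\]
contrary to \eqref{cycle}. Therefore $j=5$, and $\theta^4g$ is a cusp form in $\M_6(6)$.

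For $Q=2,3$, the Atkin--Lehner eigenvalue determines
\[
b(Q)=\leg Q\ell Q^{(\ell-5)/2}\equiv Q^{-2}\pmod\ell.
\]
Also $b(4)=b(2)^2$. It follows that
\begin{equation}\label{four}
\theta^4g=q+4q^2+9q^3+16q^4+\cdots.
\end{equation}
Now consider
\[
\Psi=\frac{\eta(2z)^8\eta(3z)^{12}}{\eta(z)^4\eta(6z)^{24}}=q^{-4}+4q^{-3}+6q^{-2}-4q^{-1}+\cdots.
\]
Its reciprocal is a holomorphic form of weight $4$ on $\Gamma_0(6)$. A nonzero form of this weight has four zeros on $X_1(6)=X_0(6)$, and all four zeros of $1/\Psi$ are at $\infty$, both in characteristic zero and modulo $\ell$. Thus $\Psi\cdot\theta^4g\,dq/q$ is a differential on $X_1(6)$ over $\overline{\mathbb F}_\ell$ which is regular away from $\infty$. Its residue at $\infty$ must vanish. By \eqref{four}, this residue is
\[
16+4\cdot9+6\cdot4-4=72,
\]
which is not divisible by $\ell$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{period}]
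Define $r$ and $s$ by $0<r<24$, $r\equiv-\ell\pmod{24}$ and $s=(\ell-r-2)/2$. Then $s$ is even and nonnegative, and the forms in $\mathcal S_{r,s}$ have weight $(\ell-2)/2$. Let $\mathcal L$ be the lattice of forms in $\mathcal S_{r,s}$ with integer coefficients.

We first recall why $F_1$ is congruent to an element of $\mathcal L$, see also \cite{AB}. Let $\Delta=\eta(z)^{24}$ and $\delta=(\ell^2-1)/24$. Since $FE^{\ell^2}=\Delta(24z)^\delta$, \eqref{frob} gives
\[
F_1E^\ell\equiv(\Delta^\delta|U)(24z)\pmod\ell.
\]
The weight $12\delta$ is a multiple of $\ell-1$, and \eqref{Ubound} gives $w(\Delta^\delta|U)<3\ell/2$. Hence $\Delta^\delta|U\in\M_{\ell-1}(1)$. Its order at $\infty$ is at least $\lceil\delta/\ell\rceil=(\ell+r)/24$. It is therefore congruent to $\Delta^{(\ell+r)/24}\phi$ for a form $\phi$ of weight $s$ with integer coefficients, and so
\begin{equation}\label{F1}
F_1\equiv E^r\phi(24z)\pmod\ell.
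\end{equation}

We have $r+2s-1=\ell-3$, $\leg8r=\leg2\ell$ and $\leg{12}r=\leg3\ell$. By Theorems \ref{yang} and \ref{ordinary}, the determinant of $T(\ell^2)$ on $\mathcal L$ is prime to $\ell$. By \eqref{hecke}, $T(\ell^2)$ acts as $U^2$ on $\mathcal L/\ell\mathcal L$. Thus $U^2$ is a permutation of this finite set, and $F_{1+T}\equiv F_1\pmod\ell$ for some even $T>0$. Applying $U^{v-1}$ gives the theorem.
\end{proof}

The proof also shows that $F_v$ is congruent to an element of $\mathcal L$ for every odd $v$. To treat arbitrary progressions, we use the fact that congruences propagate along square classes. For $p(n)$ this is due to Radu \cite{Radu13}, see also \cite{ABR}. We include a short proof.

\begin{lem}\label{square}
Let $X=\sum c(n)q^n$ be a weakly holomorphic form of integral or half-integral weight on $\Gamma_0(576)$, with a real character and integer coefficients. Let $K\ge1$, and put $X_b=\sum_{n\equiv b\ ({\rm mod}\ K)}c(n)q^n$. If $X_b\equiv0\pmod\ell$, then $X_{bd^2}\equiv0\pmod\ell$ for every $d$ prime to $6K$.
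\end{lem}

\begin{proof}
We have
\[
X_b(z)=\frac1K\sum_{j\bmod K}e^{-2\pi ibj/K}X(z+j/K).
\]
Choose $\gamma=\left(\begin{smallmatrix}d&*\\c&d'\end{smallmatrix}\right)\in\Gamma_0(576K^2)$ with $c>0$. Then
\[
\begin{pmatrix}1&j/K\\0&1\end{pmatrix}\gamma=\gamma_j\begin{pmatrix}1&jd'^2/K\\0&1\end{pmatrix},
\]
where $\gamma_j$ is integral and has bottom row $(c,\,d'-cjd'^2/K)$. The multiplier of $X$ takes the same value at $\gamma_j$ as at $\gamma$. Summing over $j$, we see that $\gamma$ transforms $X_b$ into $X_{bd^2}$, up to this multiplier. Choose $t$ so that $X_bE^t$ is holomorphic of integral weight. It is then a form on $\Gamma_1(576K^2)$, and the diamond operator given by $\gamma$ sends it to $\pm X_{bd^2}E^t$. Diamond operators preserve the forms with integer coefficients \cite[Section 12.3]{DI}. Applying this to $X_bE^t/\ell$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduce}]
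Put $N_0=24B-1$ and
\[
G=\sum_{N\equiv N_0\ ({\rm mod}\ 24m)}P(N)q^N,\qquad G_v=G|U^v,
\]
regarded as series over $\mathbb F_\ell$. By hypothesis, the coefficient of $q^N$ in $G$ vanishes when $N\equiv N_0\pmod{\ell^a}$. We must show that it vanishes when $N\equiv N_0\pmod\ell$. Let $\ell^v=\gcd(\ell^a,N_0)$. If $v=a$, then $G_v=0$. If $v<a$, we apply Lemma \ref{square} with $K=24m\ell^a$ and $d\equiv1\pmod{24m}$. It shows that the coefficient of $q^n$ in $G_v$ vanishes whenever
\begin{equation}\label{class}
\leg n\ell=\epsilon,\qquad\mbox{where }\epsilon=\leg{N_0/\ell^v}\ell.
\end{equation}
This settles the case $v=0$. Assume that $v\ge1$. The required conclusion is then $G_1=0$, which follows from \eqref{ram} if $\ell\le11$.

Suppose that $\ell\ge13$ and $G_1\ne0$. The series $G_u$ is the part of $F_u$ with exponents $n$ satisfying $\ell^un\equiv N_0\pmod{24m}$. By Theorem \ref{period}, the sequence $G_1,G_2,\ldots$ is purely periodic. Hence $G_u\ne0$ for all $u\ge1$, and in particular $v<a$.

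Let $L=576(24m)^2$. For odd $u$, the series $G_u$ is the part of an element of $\mathcal L$ lying in one class modulo $24m$. It is thus the reduction of a cusp form of weight $(\ell-2)/2$ on $\Gamma_1(L)$, and
\begin{equation}\label{odd}
G_uE\in\M_{(\ell-1)/2}(L),\qquad G_uE^\ell\in\M_{\ell-1}(L)\qquad(u\mbox{ odd}).
\end{equation}
Since $G_uE=(G_{u-1}E^\ell)|U$, it follows that
\begin{equation}\label{even}
G_uE\in\M_{\ell-1}(L),\qquad G_uE^\ell\in\M_{3(\ell-1)/2}(L)\qquad(u\ge2\mbox{ even}).
\end{equation}
Set $H=G_vE^\ell$. By \eqref{class}, \eqref{half} and \eqref{frob},
\begin{equation}\label{main}
H+\epsilon\,\theta^{(\ell-1)/2}H=(G_{v+1}E)^\ell.
\end{equation}
There are two cases.
\begin{itemize}
\item Let $v$ be odd. The form $G_{v+1}E$ is nonzero and has no constant term, so its filtration is $\ell-1$ by \eqref{even}. The right side of \eqref{main} has filtration $\ell(\ell-1)$. By \eqref{odd}, the left side has filtration at most $(\ell-1)(\ell+3)/2$, which is smaller.
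\item Let $v$ be even. By \eqref{even}, $w(H)$ is $(\ell-1)/2$ or $3(\ell-1)/2$. In either case $\ell\nmid w(H)+i$ for $0\le i\le(\ell-3)/2$. Hence the left side of \eqref{main} has filtration $w(H)+(\ell^2-1)/2$. By \eqref{odd}, the right side has filtration at most $\ell(\ell-1)/2$, which is smaller.
\end{itemize}
Both cases are impossible, so $G_1=0$.
\end{proof}

For Theorem \ref{newman}, and again in Section 3, we use a theorem of Ahlgren.

\begin{thm}[\cite{Ahlgren}]\label{ahlgren}
For every prime $\ell\ge5$ and every $e\ge1$, the series $\sum_nP(\ell n)q^n$ is congruent modulo $\ell^e$ to a cusp form on $\Gamma_0(576\ell)$ with integer coefficients, a real character, and weight $\lambda+1/2$ for some integer $\lambda\ge2$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{newman}]
Apply Theorem \ref{powers} to a progression with difference $\ell^{a+1}$. It gives an integer $n_0$ with $\leg{n_0}\ell=-1$ and $\ell\nmid P(\ell^an_0)$. This integer is positive, prime to $6\ell$, and not a square. Put $n_1=\ell^{a-1}n_0$. Then $\mathbb Q(\sqrt{n_1})$ is ramified at a prime not dividing $6\ell$.

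We continue by the method of Bruinier and Ono \cite{BO}. Let $g=\sum b(n)q^n$ be the form in Theorem \ref{ahlgren}. It is a combination, with algebraic coefficients, of eigenforms of the operators $T(Q^2)$ with $Q\nmid6\ell$. By the theorems of Shimura and Deligne, the eigenvalues of each of these forms are the traces of Frobenius elements in a two-dimensional $\ell$-adic Galois representation unramified outside $6\ell$. Reducing these representations modulo a high power of $\ell$, we obtain a Galois number field $K$, unramified outside $6\ell$, such that
\[
g|T(Q^2)\equiv2g\pmod{\ell^e}
\]
for every prime $Q$ that splits completely in $K$. We may assume that $K$ contains the roots of unity of order $576\ell^e$. Since $\sqrt{n_1}\notin K$, Chebotarev's theorem gives such a prime $Q$ with $\leg{n_1}Q=-1$. By \eqref{hecke}, we have modulo $\ell^e$
\[
b(Q^2n_1)\equiv3b(n_1),\qquad b(Q^{2i+2}n_1)\equiv2b(Q^{2i}n_1)-b(Q^{2i-2}n_1)\quad(i\ge1).
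\]
Therefore
\[
P(\ell^aQ^{2i}n_0)\equiv(2i+1)P(\ell^an_0)\pmod{\ell^e}
\]
for all $i\ge0$. The right side runs through every residue class infinitely often.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PD}]
Let $f$ be the series \eqref{PDgen}, and let $D=1/f$. Then $D$ is a holomorphic form of weight $1$ on $\Gamma_0(72)$ with a real character. Its power $D^{24}$ is a form on $\Gamma_0(6)$ which vanishes at the three cusps $0$, $1/2$ and $1/3$. We work over $\mathbb F_\ell$ and put $f_v=f|U^v$.

Suppose that $PD(\ell^an+B)\equiv0\pmod\ell$. Since $PD(0)=1$, we have $\ell^a\nmid B$. By Lemma \ref{square}, there are $v\ge0$ and $\epsilon=\pm1$ such that the coefficient of $q^n$ in $f_v$ vanishes whenever $\leg n\ell=\epsilon$.

Let $\Phi_u=f_uD$ and $H_u=\Phi_uD^{\ell-1}$. Then $\Phi_0=1$ and $\Phi_{u+1}=H_u|U$. By \eqref{Ubound} and induction, $\Phi_u\in\M_{\ell-1}(72)$ for all $u$. The form $\Phi_{v+1}$ has constant term $1$ at $\infty$ and vanishes at the cusp $0$, so its filtration is $\ell-1$. By \eqref{half},
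\[
H_v+\epsilon\,\theta^{(\ell-1)/2}H_v=\Phi_{v+1}^\ell.
\]
Comparing filtrations gives $\ell(\ell-1)\le2(\ell-1)+(\ell^2-1)/2$. This forces $\ell=5$.

It remains to consider $\ell=5$. The values $PD(1)=1$, $PD(2)=3$, $PD(15)=1027$ and $PD(20)=5382$ exclude $v=0$ and $v=1$. For larger $v$ we use the classical theta functions
\[
\varphi=\frac{\eta(z)^2}{\eta(2z)}=\sum_{n\in\mathbb Z}(-1)^nq^{n^2},\qquad
h=\frac{\eta(2z)^2\eta(3z)}{\eta(z)\eta(6z)}=\frac{3\varphi(9z)-\varphi(z)}2,
\]
see K\"ohler \cite{Kohler}. Their product is $D$. Put
\[
\xi=\varphi(z)h(5z)=1-2q+2q^4+\cdots,\qquad
\kappa=D\,\eta(6z)^4=\sum_{n\ge1}k(n)q^n.
\]
Direct multiplication gives
\[
k(1)=1,\quad k(2)=-1,\quad k(4)=0,\quad k(10)=-4,\quad k(20)=0,\quad k(25)=-21.
\]

Let $V$ be the subspace of $\M_4(6)$ consisting of the forms that vanish at $0$, $1/2$ and $1/3$. It has dimension two, with basis $D\xi=\varphi^2h^6$ and $D\kappa$. For $\Phi\in\M_4(6)$ with coefficients in $\mathbb F_5$, we have
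\[
(f\Phi)|U^2=f\cdot\big((D^{24}\Phi)|U^2\big).
\]
Two applications of \eqref{Ubound} show that $(D^{24}\Phi)|U^2\in V$. Hence $f_2$ and $\kappa|U^2$ are linear combinations of $\xi$ and $\kappa$. Since $PD(25)=23579\equiv4$ and $k(25)\equiv-1\pmod5$, we find that
\[
f_2=\xi+\kappa,\qquad \kappa|U^2=-\kappa.
\]
Both $\varphi$ and $h$ are supported on squares, with $\varphi|U=\varphi(5z)$ and $h|U=h(5z)$. So $\xi|U=\varphi(5z)h(z)$ and $\xi|U^2=\xi$. Consequently, $f_v=\xi\pm\kappa$ for even $v\ge2$, and $f_v=\varphi(5z)h(z)\pm\kappa|U$ for odd $v\ge3$. The coefficients of $q^2$ and $q^4$ are $\mp1$ and $2$ in the first case, and $\mp4$ and $-1$ in the second. None of them vanishes modulo $5$. As $\leg25=-1$ and $\leg45=1$, both values of $\epsilon$ are excluded.
\end{proof}

\section{Composite moduli}

In this section, we prove Theorem \ref{composite} and the congruence \eqref{example}. Write $\nu_Q(n)$ for the exponent of a prime $Q$ in $n$.

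A suitable value of $\nu_5(N)$ forces $P(N)$ to be divisible by any given power of another prime factor of $N$. Fixing the value $\nu_5(N)=j$ requires a difference divisible by $5^{j+1}$, whereas Watson's congruence supplies only $5^j$. We recover the missing factor by fixing the exponent of a second prime, in a way that does not depend on $j$. Each of these two mechanisms has appeared separately, in Yang \cite{Yang11} and in Lovejoy and Ono \cite{LO}. The point here is that they can be imposed together. The following lemma is Yang's argument.

\begin{lem}\label{rec}
Let $g=\sum b(n)q^n$ be a cusp form of weight $\lambda+1/2$ on $\Gamma_0(L)$ with $\lambda\ge1$, a real character and integer coefficients. Let $R\ge1$, and let $Q\nmid LR$ be prime. There is an even integer $t>0$ such that $R\mid b(n)$ whenever $\nu_Q(n)\equiv-1\pmod t$.
\end{lem}

\begin{proof}
Define $g_{-1}=0$, $g_0=g$ and
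\[
g_{i+1}=g_i|T(Q^2)-Q^{2\lambda-1}g_{i-1}.
\]
The middle term of \eqref{hecke} vanishes at multiples of $Q$. It follows by induction that, for $Q\nmid n$, the coefficient of $q^{Qn}$ in $g_i$ is $b(Q^{2i+1}n)$. The forms with integer coefficients in our space make up a finitely generated group, so they fall into finitely many classes modulo $R$. The step from $(g_{i-1},g_i)$ to $(g_i,g_{i+1})$ is invertible modulo $R$. Hence the sequence $(g_i)_{i\ge-1}$ is purely periodic modulo $R$. If $t/2$ is a period, then $g_i\equiv0\pmod R$ whenever $2i+1\equiv-1\pmod t$.
\end{proof}

We also need Watson's expansion. The estimate below is a weaker form of the one proved by Hirschhorn and Hunt.

\begin{thm}[\cite{Watson,HH}]\label{watson}
For $j\ge1$ there are integers $x_{j,i}$, almost all zero, such that $5^{j+i-1}\mid x_{j,i}$ and
\[
\sum_nP(5^jn)q^n=\sum_{i\ge1}x_{j,i}\frac{\eta(120z)^{6i}}{\eta(24z)^{6i}}\times
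\begin{cases}1/\eta(120z),&j\mbox{ odd},\\ 1/\eta(24z),&j\mbox{ even}.\end{cases}
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{composite}]
Replacing $m$ by $7m$ if necessary, we may assume that $m$ has a prime factor $Q\ge7$. Write $m=5^em'$ with $5\nmid m'$. Let
\[
\Xi_i=\frac{\eta(120z)^{6i-1}}{\eta(24z)^{6i}}.
\]
By Theorem \ref{watson}, for every odd $j$ the series $5^{-j}\sum_nP(5^jn)q^n$ is congruent modulo $5^{e+1}$ to an integral combination of $\Xi_1,\ldots,\Xi_{e+1}$.

For large $t$, the function $(\eta(24z)^5/\eta(120z))^{5^t}$ is congruent to $1$ modulo $5^{e+1}$. Its product with $\Xi_i$ has the form $\eta(24z)^x\eta(120z)^y$, where $x+5y>0$, $5x+y>0$ and $x+y$ is odd. This product is therefore a cusp form of half-integral weight on $\Gamma_0(2880)$ with a real character. Apply Lemma \ref{rec} to these $e+1$ forms, with the prime $Q$ and $R=5^{e+1}$. We obtain an even integer $u\ge\nu_Q(m)$ such that, for \emph{every} odd $j$,
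\begin{equation}\label{five}
5^{j+e+1}\mid P(N)\quad\mbox{if }5^j\mid N\mbox{ and }\nu_Q(N)=u-1.
\end{equation}

Put $A'=m'Q^{u-\nu_Q(m)}$. For each prime $\ell\mid A'$, apply Theorem \ref{ahlgren} modulo $R=\ell^{\nu_\ell(m'A')}$, and then Lemma \ref{rec} with the prime $5$. Taking a common multiple of the resulting periods, we obtain an even integer $t'$ such that
\begin{equation}\label{others}
m'A'\mid P(N)\quad\mbox{if }\nu_5(N)\equiv-1\ ({\rm mod}\ t')\mbox{ and every prime factor of $A'$ divides $N$}.
\end{equation}

Now take any $j\ge e$ with $j\equiv-1\pmod{t'}$, and note that $j$ is odd. Let $A=5^{j+1}A'$, and choose $B$ so that
\[
24B-1\equiv\frac A{5Q}\pmod A.
\]
Every integer $N=24(An+B)-1$ satisfies $\nu_5(N)=j$ and $\nu_Q(N)=u-1\ge1$, and it is divisible by every prime factor of $A'$. By \eqref{five} and \eqref{others}, $P(N)=p(An+B)$ is divisible by $5^{j+e+1}m'A'=mA$. Since $m\mid A$ and there are infinitely many choices of $j$, the theorem follows.
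\end{proof}

We finish with the example \eqref{example}, where the extra factor $5$ comes instead from Jacobi's identity. For $M=13\cdot5^{13}$ and $B=10976155599$, we have
\[
24(Mn+B)-1=5^{12}\cdot13\,y,\qquad y=120n+83\equiv3\pmod5.
\]
By Theorem \ref{watson}, the series $5^{-12}\sum_nP(5^{12}n)q^n$ is congruent modulo $5$ to a multiple of
\[
\frac{\eta(120z)^6}{\eta(24z)^7}\equiv\eta(120z)^4\eta(24z)^3=\eta(120z)^4\sum_{x\ge1}\leg{-4}xxq^{3x^2}.
\]
Modulo $5$, this series involves only exponents congruent to $2$ or $3$ modulo $5$. Since $13y\equiv4\pmod5$, it follows that $5^{13}\mid p(Mn+B)$.

For $\ell=13$ we have $r=11$ and $s=0$. As $p(6)=11$, \eqref{F1} gives
\[
P(13n)\equiv11\,b(n)\pmod{13},\qquad\mbox{where }\sum b(n)q^n=E^{11}.
\]
The form $E^{11}$ spans $\mathcal S_{11,0}$, so it is an eigenform of $T(25)$. From $b(11)=1$, $b(275)=-2069$ and \eqref{hecke}, its eigenvalue is $-2069-5^4\equiv10\pmod{13}$. We have $5^4\equiv1$ and $5^9\equiv5\pmod{13}$, and $\leg y5=-1$. So \eqref{hecke} yields $b(5^{2i}y)\equiv u_ib(y)\pmod{13}$, where
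\[
u_0=1,\qquad u_1=9,\qquad u_{i+1}=10u_i-5u_{i-1}.
\]
These numbers are listed in Table 3.1. Since $u_6\equiv0\pmod{13}$, we conclude that $13\mid p(Mn+B)$, and \eqref{example} is proved.

\begin{center}
\begin{tabular}{c|ccccccc}
$i$&0&1&2&3&4&5&6\\ \hline
$u_i\bmod13$&1&9&7&12&7&10&0
\end{tabular}

\smallskip
Table 3.1: The multipliers $u_i$ modulo $13$.
\end{center}

\begin{thebibliography}{99}\small

\bibitem{Ahlgren} S. Ahlgren, Distribution of the partition function modulo composite integers $M$, Math. Ann. 318 (2000), 795--803.

\bibitem{ABR} S. Ahlgren, O. Beckwith and M. Raum, Scarcity of congruences for the partition function, Amer. J. Math. 145 (2023), 1509--1548.

\bibitem{AB} S. Ahlgren and M. Boylan, Arithmetic properties of the partition function, Invent. Math. 153 (2003), 487--502.

\bibitem{ALL} G.E. Andrews, R.P. Lewis and J. Lovejoy, Partitions with designated summands, Acta Arith. 105 (2002), 51--66.

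\bibitem{Atkin67} A.O.L. Atkin, Proof of a conjecture of Ramanujan, Glasgow Math. J. 8 (1967), 14--32.

\bibitem{Atkin68} A.O.L. Atkin, Multiplicative congruence properties and density problems for $p(n)$, Proc. London Math. Soc. (3) 18 (1968), 563--576.

\bibitem{BW} M. Boylan and J.J. Webb, The partition function modulo prime powers, Trans. Amer. Math. Soc. 365 (2013), 2169--2206.

\bibitem{BO} J.H. Bruinier and K. Ono, Coefficients of half-integral weight modular forms, J. Number Theory 99 (2003), 164--179.

\bibitem{CJJS} W.Y.C. Chen, K.Q. Ji, H.-T. Jin and E.Y.Y. Shen, On the number of partitions with designated summands, J. Number Theory 133 (2013), 2929--2938.

\bibitem{DI} F. Diamond and J. Im, Modular forms and modular curves, in: Seminar on Fermat's Last Theorem, CMS Conf. Proc. 17, Amer. Math. Soc., 1995, 39--133.

\bibitem{FKO} A. Folsom, Z.A. Kent and K. Ono, $\ell$-adic properties of the partition function, Adv. Math. 229 (2012), 1586--1609.

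\bibitem{Gross} B.H. Gross, A tameness criterion for Galois representations associated to modular forms (mod $p$), Duke Math. J. 61 (1990), 445--517.

\bibitem{HH} M.D. Hirschhorn and D.C. Hunt, A simple proof of the Ramanujan conjecture for powers of $5$, J. Reine Angew. Math. 326 (1981), 1--17.

\bibitem{Jochnowitz} N. Jochnowitz, A study of the local components of the Hecke algebra mod $l$, Trans. Amer. Math. Soc. 270 (1982), 253--267.

\bibitem{Katz} N.M. Katz, A result on modular forms in characteristic $p$, in: Modular Functions of One Variable V, Lecture Notes in Math. 601, Springer, 1977, 53--61.

\bibitem{KO} I. Kiming and J.B. Olsson, Congruences like Ramanujan's for powers of the partition function, Arch. Math. 59 (1992), 348--360.

\bibitem{Kohler} G. K\"ohler, Eta Products and Theta Series Identities, Springer, 2011.

\bibitem{LO} J. Lovejoy and K. Ono, Extension of Ramanujan's congruences for the partition function modulo powers of $5$, J. Reine Angew. Math. 542 (2002), 123--132.

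\bibitem{Ono} K. Ono, Distribution of the partition function modulo $m$, Ann. of Math. 151 (2000), 293--307.

\bibitem{Radu12} C.-S. Radu, A proof of Subbarao's conjecture, J. Reine Angew. Math. 672 (2012), 161--175.

\bibitem{Radu13} C.-S. Radu, Proof of a conjecture by Ahlgren and Ono on the non-existence of certain partition congruences, Trans. Amer. Math. Soc. 365 (2013), 4881--4894.

\bibitem{Ramanujan} S. Ramanujan, Congruence properties of partitions, Proc. London Math. Soc. (2) 18 (1920), xix--xx.

\bibitem{Rolen} L. Rolen, Ramanujan-type congruences for the smallest parts function, arXiv:2611.04178.

\bibitem{Shimura} G. Shimura, On modular forms of half integral weight, Ann. of Math. 97 (1973), 440--481.

\bibitem{Wang} W. Wang, Explicit constructions for Ramanujan-type congruences, arXiv:2606.19008.

\bibitem{Watson} G.N. Watson, Ramanujans Vermutung \"uber Zerf\"allungsanzahlen, J. Reine Angew. Math. 179 (1938), 97--128.

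\bibitem{Yang11} Y. Yang, Congruences of the partition function, Int. Math. Res. Not. 2011, 3261--3288.

\bibitem{Yang14} Y. Yang, Modular forms of half-integral weights on $\mathrm{SL}(2,\mathbb Z)$, Nagoya Math. J. 215 (2014), 1--66.

\end{thebibliography}

\end{document}
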